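\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{intthm}{Theorem}
\newtheorem{intcor}[intthm]{Corollary}
\renewcommand{\theintthm}{\Alph{intthm}}
\theoremstyle{definition}
\newtheorem{defi}[lemma]{Definition}
\newtheorem{exa}[lemma]{Example}
\newtheorem{rema}[lemma]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mcL}{\mathcal{L}}
\newcommand{\xm}{x^{[m]}}
\newcommand{\ev}{\mathrm{ev}}

\begin{document}

\title[Long arcs and normal rational curves in characteristic two]
{Long arcs and normal rational curves\\ in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
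Segre's third problem on arcs asks for which $n$ every arc of $n$ points in
$\PP^{k-1}(\F_q)$ lies on a normal rational curve. Equivalently, it asks which
lengths force an MDS code to be a generalized Reed--Solomon code. We study this
problem when $q$ is even and $k$ is comparable with $q$. We prove that the
conclusion holds for $n\geq q+1-\frac{1}{250}\min\{k,\frac q2-k\}$, provided that
the minimum is at least $250\sqrt q$. Thus, at every rate other than $1/2$, the
Reed--Solomon codes remain the only MDS codes when the length drops below the
maximum $q+1$ by a positive proportion of $q$. The proof compares a code with its
inverse Frobenius twist. The Hilbert function of a Gorenstein algebra of
codimension three shows that the twisted code grows slowly under coordinatewise
products, and slow growth forces every plane projection of the arc onto a conic.
\end{abstract}

\maketitle
\tableofcontents

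%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

\subsection{Review of arcs and Segre's problems}

An \emph{arc} of size $n\geq k$ in $\PP^{k-1}(\F_q)$ is a set of $n$ points any
$k$ of which are linearly independent. Taken as the columns of a matrix, these
points generate a linear $[n,k]$ code attaining the Singleton bound, i.e., an
\emph{MDS code}, and every linear MDS code arises in this way. The basic examples
are the subsets of a \emph{normal rational curve}, that is, of the image of
$\PP^1(\F_q)$ under a basis of the binary forms of degree $k-1$. The corresponding
codes are the \emph{generalized Reed--Solomon codes} (the point at infinity is
allowed). They have length at most $q+1$.

In 1955, B.~Segre posed three problems (cf.~\cite{Seg}, \cite[\S\,1]{BL}), which
may be stated as follows.
\begin{itemize}
\item[(I)] Find the largest size of an arc.
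\item[(II)] Decide when every arc of size $q+1$ is a normal rational curve.
\item[(III)] Decide for which $n$ every arc of size $n$ lies on a normal rational
curve.
\end{itemize}
The MDS conjecture is the expected answer to (I). Problem (II) asks for uniqueness
in the extremal case, and problem (III) asks for stability. The present paper is
concerned with (III).

\subsection{Previous work related to the three problems}

S.~Ball proved the MDS conjecture over prime fields (cf.~\cite{Bal}). The other
fields were treated in 2026. Even $q$ is due to Kumar \cite{Kum} and,
independently, to Chen and Huang \cite{CH}. After work of Fan \cite{Fan},
characteristic at least five was settled in \cite{P5}, and a proof in all
characteristics is given in \cite{Lin}. Problem (II) is the subject of the recent
preprints \cite{Even} (for even $q$) and \cite{Odd} (for odd $q$).

For problem (III) with $q$ even, the classical results are those of Bruen, Thas and
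Blokhuis \cite{BTB} and their improvement by Storme and Thas \cite{ST}. For
$k\geq5$, they give a positive answer when
\[
n\;\geq\;q-\tfrac12\sqrt q+k+O(1).
\]
These arguments reduce to low dimension by projection and then count points on
Segre's envelope. They say nothing once $k$ exceeds $\frac12\sqrt q+O(1)$. We are
not aware of an earlier result that allows $k$, $n-k$ and the deficiency $q+1-n$ all
to be proportional to $q$. In the other direction, elliptic curves provide
well-known arcs of size about $q/2$ that lie on no normal rational curve.

\subsection{Stability with a linear deficiency}

Our main result is the following.

\begin{intthm}[cf.\ Theorem \ref{Tmain}]\label{TA}
Let $q$ be a power of $2$, and let $k$ be an integer such that
\[
\mu_0:=\min\Big\{k,\ \frac q2-k\Big\}\;\geq\;250\sqrt q .
\]
Then every arc in $\PP^{k-1}(\F_q)$ of size
\[
n\;\geq\;q+1-\frac{\mu_0}{250}
\]
is contained in a normal rational curve.
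\end{intthm}

In particular, no arc of such a size $n\leq q$ is complete. By duality of codes,
the theorem applies on both sides of the rate $1/2$.

\begin{intcor}[cf.\ Corollary \ref{Ccodes}]\label{CB}
Let $\alpha>0$, and let $q\geq(250/\alpha)^2$ be a power of $2$. Suppose that
$n\geq q+1-\alpha q/250$ and that $k$ or $n-k$ lies in the interval
$[\alpha q,(\frac12-\alpha)q]$. Then every linear $[n,k]$ MDS code over $\F_q$ is a
generalized Reed--Solomon code.
\end{intcor}

Hence, for $q$ even and each fixed rate $k/n$ other than $1/2$, the deficiency up
to which problem (III) has a positive answer is of order exactly $q$.

Let us also say what is not proved here. We do not determine the exact threshold in
(III), and we have not optimized the constant $250$. The method needs $n-k>q/2$, so
it does not reach the rate $1/2$. It does not apply to odd $q$.

\subsection{The twisted code and its growth}

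Project an arc of size $n=q+1-\delta$ to the plane from $k-3$ of its points, and
let $Z$ index the remaining points. We consider three subspaces of the algebra
$\F_q^Z$. The first is the three-dimensional code $B$ of the plane arc. The second
is the space $K$ of coordinatewise \emph{square roots} of the words of the original
code. The third is the orthogonal complement $D$ of $K$. For $a\in Z$, let
$P_a\subseteq B$ consist of the words vanishing at $a$. Put $j:=n-k-q/2$, so that
$\dim D=2j+2+\delta$.

\begin{intthm}[cf.\ Corollary \ref{Cblock} and Theorem \ref{Tgrowth}]\label{TC}
Suppose that $q$ is even, $4\leq k\leq q/2$, $j\geq1$ and $k+\delta\geq5$. Then,
for every $a\in Z$, the following assertions hold.
\begin{itemize}
\item[(i)] $D$ contains $\varphi_aP_a^{\,j}$, where $\varphi_a$ is an explicit
vector vanishing only at $a$.
\item[(ii)] $\dim(BD)\leq\dim D+2\delta+4$.
\item[(iii)] $\dim(KP_a^{\,i})\leq k+2\delta+4i$ for $1\leq i\leq j+1$.
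\end{itemize}
\end{intthm}

Thus $D$ is almost invariant under multiplication by $B$, and it contains a
geometric progression filling about half of it. From this we deduce that most of the
plane arc lies on an irreducible curve of small degree, on which the projection from
each point of the arc has degree at most two. This curve turns out to be a conic
containing the whole plane arc.

Several ingredients have precedents. For hyperovals, the interpolation property
behind (i) is the theorem of Segre and Bartocci \cite{SB} that an o-polynomial has
only terms of even degree. Its proof below uses a function of large degree whose
restriction to each line has small degree, as in the lifted codes of \cite{GKS}.
Assertions (ii) and (iii) rest on Stanley's theorem on Gorenstein Hilbert functions
\cite{Sta}. Reed--Solomon codes were characterized by the dimensions of
coordinatewise products in \cite{MZ}, and the final passage to Cauchy matrices is
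classical (cf.~\cite{RL}). None of the preprints of 2026 cited above is used in the
proofs.

\subsection{Organization of the present paper}

In \S\,\ref{S2}, we introduce the twisted code and prove Theorem \ref{TC}, (i). The
remaining assertions of that theorem are proved in \S\,\ref{S3}. In \S\,\ref{S4},
we extract a polynomial relation of small degree from these estimates. Theorem
\ref{TA} and Corollary \ref{CB} are proved in \S\,\ref{S5}.

\subsection{Notation and conventions}\label{SSnot}

Throughout, $q=2m\geq4$ is a power of $2$, $\F:=\F_q$, and $\Fb$ is an algebraic
closure of $\F$. Note that $\sqrt y=y^m$ for $y\in\F$. For a vector $y$ with entries
in $\F$, we write $y'$ for the vector of their square roots. We regard an arc as a
family of linear forms $L_1,\dots,L_n$ on $\F^k$, any $k$ of which are independent.

We write $S=\bigoplus_iS_i:=\F[x_1,x_2,x_3]$ and $\xm:=(x_1^m,x_2^m,x_3^m)$. A
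linear form $\ell\in S_1$ is identified with its coefficient vector, so that
$\ell'\cdot\xm=\ell^m$. In characteristic two, the cross product is symmetric and
satisfies
\begin{equation}\label{Ecross}
(y_1\times y_2)\times y_3=(y_1\cdot y_3)\,y_2+(y_2\cdot y_3)\,y_1 .
\end{equation}

For a finite set $Z$, multiplication in $\F^Z$ is coordinatewise. The product of two
subspaces is the span of the products of their elements, and $(-)^\perp$ refers to
the standard bilinear form. Recall that the dual of an MDS code is MDS, and that the
words of an $[n,k]$ MDS code supported in a given set of $s$ coordinates form a space
of dimension $\max\{0,s-(n-k)\}$.

Finally, let $T$ be a linear operator and $W$ a finite-dimensional subspace, and put
$W^{(i)}:=W+TW+\dots+T^iW$. Then $T$ maps $W^{(i)}/W^{(i-1)}$ onto
$W^{(i+1)}/W^{(i)}$. Hence
\begin{equation}\label{Econcave}
\text{the function }i\mapsto\dim W^{(i)}\text{ is concave.}
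\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The inverse Frobenius twist of an arc}\label{S2}

In this section, we show that the square roots of the coordinates of an arc are
polynomials of degree $m$ in its projection to a line.

\subsection{Forms on a union of lines}

\begin{lemma}\label{Lglue}
Let $\ell_1,\dots,\ell_r\in S_1$ define distinct lines, no three of them concurrent.
For each $c$, let $f_c$ be a form of degree $e$ on $\ker\ell_c$. Suppose that $f_a$
and $f_c$ agree on $\ker\ell_a\cap\ker\ell_c$ for all $a,c$. Then some $f\in S_e$
restricts to $f_c$ for every $c$.
\end{lemma}

\begin{proof}
By induction, choose $f$ with the required restrictions for $c<r$. On $\ker\ell_r$,
the form $f_r-f$ vanishes at $r-1$ distinct points. So it is the restriction of
$\ell_1\cdots\ell_{r-1}g$ for some form $g$, which is zero if $e<r-1$. Replace $f$
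by $f+\ell_1\cdots\ell_{r-1}g$.
\end{proof}

\begin{prop}\label{Pplane}
Suppose that the form $x_3$, together with forms
$\ell_c=\alpha_cx_1+\beta_cx_2+\gamma_cx_3$, constitutes a plane arc over $\F$.
Then there is a binary form $\lambda$ of degree $m$ such that
$\lambda(\alpha_c,\beta_c)=\sqrt{\gamma_c}$ for all $c$.
\end{prop}

\begin{proof}
Parametrize $\ker\ell_c$ by $x=s\,(\beta_c,\alpha_c,0)+t\,(y_1,y_2,1)$, where
$y_1,y_2\in\F$ and $\alpha_cy_1+\beta_cy_2=\gamma_c$. On this line, we have $x_3=t$
and $x_1x_2=Q_0s^2+\gamma_cst+Q_2t^2$ for some $Q_0,Q_2\in\F$. Put
\[
f_c:=t^m\big(\sqrt{Q_0}\,s+\sqrt{Q_2}\,t\big)+\sqrt{\gamma_c}\,s^mt .
\]
Since $s^{2m}=s$ and $t^{2m}=t$ for $s,t\in\F$, the equality $f_c(x)^2=x_1x_2x_3$
holds for every $\F$-rational vector $x\in\ker\ell_c$. The zero form has the same
property on the line $x_3=0$. All the intersection points of our lines are rational.
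Hence these forms glue, by Lemma \ref{Lglue}, to some $f\in S_{m+1}$. It vanishes on
$x_3=0$, so $f=x_3g$ with $g\in S_m$. Dividing $f_c$ by $t$ and setting
$(s,t)=(1,0)$, we get $g(\beta_c,\alpha_c,0)=\sqrt{\gamma_c}$, because $m\geq2$.
\end{proof}

\subsection{Plane projections and the twisted code}\label{SSsetup}

Let $L_1,\dots,L_n$ be an arc of linear forms on $\F^k$. We put
\begin{gather*}
\delta:=q+1-n,\qquad j:=n-k-m=m+1-k-\delta,\qquad N:=n-k+3=m+j+3,\\
M:=N-k=2j+2+\delta,\qquad d:=q-N=k+\delta-4 .
\end{gather*}
From now on, we assume that
\begin{equation}\label{Estanding}
4\leq k\leq m,\qquad j\geq1,\qquad d\geq1 .
\end{equation}
Choose a set $A$ of $k-3$ indices, and let $Z$ be its complement, so that $|Z|=N$.
Identify $X:=\bigcap_{i\in A}\ker L_i$ with $\F^3$. The forms $\ell_c:=L_c|_X$
($c\in Z$) constitute a plane arc, called the \emph{projection from $A$}. For
$a\neq c$, the vector
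\[
x_{ac}:=\ell_a\times\ell_c=x_{ca}
\]
spans $\ker\ell_a\cap\ker\ell_c$.

\begin{defi}
We define subspaces of $\F^Z$ by
\[
B:=\{(\ell_c(x))_c\mid x\in X\},\qquad
K:=\{(\sqrt{L_c(y)})_c\mid y\in\F^k\},\qquad D:=K^\perp .
\]
We call $K$ the \textbf{twisted code}. For $a\in Z$, we put
$P_a:=\{\xi\in B\mid\xi_a=0\}$.
\end{defi}

The codes $K$ and $D$ are MDS, of dimensions $k$ and $M$ respectively. The code $K$
contains the three-dimensional space $B':=\{(\ell'_c\cdot y)_c\mid y\in\F^3\}$. For
a linear form $\zeta$, we have $\zeta(x_{ac})=\ell_c(\zeta\times\ell_a)$, and the
vectors $\zeta\times\ell_a$ fill $\ker\ell_a$. It follows that, for $i\geq1$,
\begin{equation}\label{Epencil}
P_a^{\,i}=\{(g(x_{ac}))_c\mid g\text{ is a form of degree $i$ on }\ker\ell_a\},
\end{equation}
where $x_{aa}:=0$.

\begin{exa}[Standard example]
Let $L_c$ be the evaluation at $\tau_c\in\F$ on the polynomials of degree less than
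$k$. Then $K$ consists of the polynomials of degree less than $k$ in $\sqrt\tau$. Up
to rescaling the coordinates, $D$ consists of the polynomials of degree less than
$M$ in $\sqrt\tau$, and $B$ is spanned by $1,\tau,\tau^2$. Hence $\dim(BD)=M+4$.
This accounts for the constant $4$ in Theorem \ref{TC}, (ii).
\end{exa}

\begin{prop}\label{Pinterp}
For $a\in Z$ and $w\in K$, there is a form $\lambda$ of degree $m$ on $\ker\ell_a$
such that $\lambda(x_{ac})=w_c$ for all $c\in Z\setminus\{a\}$.
\end{prop}

\begin{proof}
Let $b_1,b_2$ be a basis of $\ker\ell_a\subseteq X$. By \eqref{Epencil}, we have to
show, for $y\in\F^k$, that $\sqrt{L_c(y)}$ is a binary form of degree $m$ in
$(L_c(b_1),L_c(b_2))$ as $c$ runs over $Z\setminus\{a\}$. The vectors $y$ with this
property form a subspace, which contains $b_1$ and $b_2$.

For $i\in A\cup\{a\}$, choose $y_i$ on which $L_i$ takes the value $1$ and the other
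forms indexed by $A\cup\{a\}$ vanish. The span of $b_1,b_2,y_i$ is the common kernel
of $k-3$ forms of the arc. On this span, $L_i$ and the $L_c$
($c\in Z\setminus\{a\}$) satisfy the hypothesis of Proposition \ref{Pplane}. Hence
$y_i$ has the required property. The $y_i$, together with $b_1$ and $b_2$, span
$\F^k$.
\end{proof}

Define $\varphi_a\in\F^Z$ by $\varphi_a(a):=0$ and
\begin{equation}\label{Ephi}
\varphi_a(c):=\prod_{e\in Z\setminus\{a,c\}}\det(\ell_a,\ell_c,\ell_e)^{-1}
\qquad(c\neq a).
\end{equation}

\begin{cor}\label{Cblock}
For every $a\in Z$, we have $\varphi_aP_a^{\,j}\subseteq D$.
\end{cor}

\begin{proof}
Lagrange's identity for the $N-1$ points $x_{ac}$ of the line $\ker\ell_a$ states
that $\sum_c\varphi_a(c)g(x_{ac})=0$ for every form $g$ of degree $N-3=m+j$. The
assertion now follows from Proposition \ref{Pinterp} and \eqref{Epencil}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
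\section{Growth of the twisted code}\label{S3}

This section completes the proof of Theorem \ref{TC}. We attach to each word of $K$
an element of degree $d$ in a Gorenstein ideal. These elements must have many
syzygies, and the syzygies bound the dimensions of products. We keep the notation of
\S\,\ref{SSsetup}.

\subsection{A Gorenstein ideal of codimension three}

Put
\[
\Pi:=\prod_{c\in Z}\ell_c,\qquad I:=(x_1^m,x_2^m,x_3^m):\Pi\ \subseteq\ S .
\]
We use the following theorem of Stanley \cite[Theorem 4.2]{Sta} (see also
\cite{Zan}). It is a consequence of the Buchsbaum--Eisenbud structure theorem
\cite{BE}, and it holds over any field.

\begin{thm}[Stanley]\label{TStanley}
Let $R$ be a graded Artinian Gorenstein quotient of a polynomial ring in three
variables, with socle degree $\sigma$. Then $\dim R_i=\dim R_{\sigma-i}$, and
$\dim R_i$ is nondecreasing for $0\leq i\leq\sigma/2$.
\end{thm}

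\begin{prop}\label{PHilb}
For $0\leq i\leq j+1$, we have $\dim I_{d+i}\leq\sum_{l=0}^i(d+l+1)$.
\end{prop}

\begin{proof}
First, we show that $I_{d-1}=0$. An element $\rho\in I_{d-1}$ satisfies
$\Pi\rho=s\cdot\xm$ for some $s\in(S_{m-1})^3$. Parametrize $\ker\ell_c$ by
$x=t_1b_1+t_2b_2$ with $b_1,b_2\in\F^3$. On this line, we obtain
\[
(s\cdot b_1')\,t_1^m+(s\cdot b_2')\,t_2^m=0 .
\]
Since $\deg s<m$, both coefficients vanish. So $s$ is proportional to $\ell'_c$
along $\ker\ell_c$. In particular, $s(x_{ac})$ is proportional to both $\ell'_a$ and
$\ell'_c$, and it is therefore zero. Thus $s$ has $N-1>m-1$ zeros on each of the $N$
lines. It follows that $s=0$, and so $\rho=0$.

As $d\geq1$, this shows that $I\neq S$. The complete intersection
$S/(x_1^m,x_2^m,x_3^m)$ is Gorenstein with socle degree $3m-3$, and $R:=S/I$ is its
quotient by the annihilator of a nonzero form of degree $N$. Hence $R$ is Gorenstein
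with socle degree $3m-3-N=2d+j$. By Theorem \ref{TStanley}, we have
$\dim R_e\geq\dim R_{d-1}=\dim S_{d-1}$ whenever $d-1\leq e\leq d+j+1$. Therefore
$\dim I_{d+i}\leq\dim S_{d+i}-\dim S_{d-1}$, which is the asserted bound.
\end{proof}

\begin{prop}\label{Psw}
For each $w\in K$, there exist $s_w\in(S_m)^3$ and $\rho_w\in I_d$ such that
\[
s_w\times\ell'_c\equiv w_c\,\xm\pmod{\ell_c}\quad\text{for all }c\in Z,
\qquad\qquad s_w\cdot\xm=\Pi\rho_w .
\]
\end{prop}

\begin{proof}
Fix $a\in Z$, and apply Proposition \ref{Pinterp} to $w$ and to the words of $B'$.
We obtain a triple $s^{(a)}$ of forms of degree $m$ on $\ker\ell_a$ with
\[
s^{(a)}(x_{ac})=w_a\ell'_c+w_c\ell'_a\qquad(c\neq a).
\]
The right-hand side is symmetric in $a$ and $c$. So the triples $s^{(a)}$ glue, by
Lemma \ref{Lglue}, to some $s_w\in(S_m)^3$. We have
\[
s_w(x_{ac})\times\ell'_a=w_a\,(\ell'_c\times\ell'_a)=w_a\,x'_{ac}.
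\]
Thus the entries of $s_w\times\ell'_a-w_a\xm$ have $N-1>m$ zeros on the line
$\ker\ell_a$. This proves the congruences.

Now take the cross product of the $c$-th congruence with $\xm$. By \eqref{Ecross}
and $\ell'_c\cdot\xm=\ell_c^m$, we get $(s_w\cdot\xm)\,\ell'_c\equiv0\pmod{\ell_c}$.
Hence $\Pi$ divides $s_w\cdot\xm$. The quotient $\rho_w$ has degree $2m-N=d$, and it
lies in $I$ by definition.
\end{proof}

\subsection{Logarithmic sections}

An element $Y\in K\otimes S_i$ has coordinates $Y_c\in S_i$ ($c\in Z$).

\begin{defi}
We call $Y$ a \textbf{logarithmic section} of degree $i$ if $\ell_c$ divides $Y_c$
for every $c\in Z$. The space of these sections is denoted by $\mcL_i$.
\end{defi}

\begin{prop}\label{Plog}
For $0\leq i\leq j+1$, the codimension of $\mcL_i$ in $K\otimes S_i$ is at most
$\sum_{l=0}^i(k+\delta+4l)$.
\end{prop}

\begin{proof}
Choose $w_1,\dots,w_{k-3}\in K$ forming a basis modulo $B'$, and let $s_r,\rho_r$ be
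attached to $w_r$ by Proposition \ref{Psw}. Suppose that $h_1,\dots,h_{k-3}\in S_i$
satisfy $\sum_rh_r\rho_r=0$. Then $\sum_rh_rs_r$ is a syzygy of the regular sequence
$x_1^m,x_2^m,x_3^m$. So it equals $\xm\times y$ for some $y\in(S_i)^3$. Modulo
$\ell_c$, the identity \eqref{Ecross} gives
\[
\Big(\sum_r(w_r)_c\,h_r\Big)\xm\equiv(\xm\times y)\times\ell'_c
\equiv(\ell'_c\cdot y)\,\xm .
\]
Hence $Y_c:=\sum_r(w_r)_c\,h_r+\ell'_c\cdot y$ defines an element $Y\in\mcL_i$. Its
image in $(K/B')\otimes S_i$ is $\sum_rw_r\otimes h_r$. The tuples $(h_r)$ in
question form the kernel of a linear map $(S_i)^{k-3}\to I_{d+i}$. Consequently, the
codimension of $\mcL_i$ is at most $3\dim S_i+\dim I_{d+i}$. By Proposition
\ref{PHilb}, this is at most
\[
\sum_{l=0}^i\big(3(l+1)+d+l+1\big)=\sum_{l=0}^i(k+\delta+4l).\qedhere
\]
\end{proof}

\begin{rema}\label{RMDS}
Since $\mcL_0=0$, the case $i=0$ shows that $\delta\geq0$ under \eqref{Estanding}.
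An arc of size $q+2$ with $6\leq k\leq m$ would satisfy \eqref{Estanding}, so no
such arc exists. This instance of the MDS conjecture is already known
(cf.~\cite{Kum}, \cite{CH}). The stability theorem comes from the cases $i\geq1$.
\end{rema}

\subsection{The growth estimates}

\begin{thm}\label{Tgrowth}
The following assertions hold.
\begin{itemize}
\item[(i)] $\dim(BD)\leq M+2\delta+4$.
\item[(ii)] $\dim(KP_a^{\,i})\leq k+2\delta+4i$ for $a\in Z$ and $1\leq i\leq j+1$.
\end{itemize}
\end{thm}

\begin{proof}
A section $Y\in\mcL_1$ has the form $Y_c=\omega_c\ell_c$ with $\omega\in\F^Z$, and
$\omega B\subseteq K$. Hence $\mcL_1$ embeds in $(BD)^\perp$. By Proposition
\ref{Plog}, we have $\dim\mcL_1\geq3k-(2k+2\delta+4)=k-2\delta-4$. Since $N-k=M$,
this proves (i).

For (ii), let $\kappa_l$ be the rank of the map
\[
\ev_l:K\otimes(S/\ell_a)_l\to\F^{Z\setminus\{a\}},\qquad
w\otimes g\mapsto(w_c\,g(x_{ac}))_c .
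\]
Then $\kappa_0=k$, and $\kappa_l=\dim(KP_a^{\,l})$ for $l\geq1$. Filter
$K\otimes S_i$ by the powers of $\ell_a$. The graded pieces are
$K\otimes(S/\ell_a)_l$ for $0\leq l\leq i$. If $\ell_a^{\,i-l}Y$ belongs to
$\mcL_i$, then $\ell_c$ divides $Y_c$ for all $c\neq a$, so the class of $Y$ is
killed by $\ev_l$. Thus the codimension of $\mcL_i$ is at least
$\sum_{l=0}^i\kappa_l$, and Proposition \ref{Plog} yields
\[
\sum_{l=0}^i\kappa_l\leq(i+1)(k+\delta+2i).
\]
Over $\Fb$, the space $P_a$ has a basis $\xi_0,\xi_1$ such that $\xi_0$ vanishes
only at $a$. Applying \eqref{Econcave} to multiplication by $\xi_1/\xi_0$, we see
that $\kappa_l$ is concave in $l$. So the left-hand side is at least
$(i+1)(k+\kappa_i)/2$. This gives $\kappa_i\leq k+2\delta+4i$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{From slow growth to a plane curve}\label{S4}

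In this section, we construct a curve of small degree through most of the plane arc.
In addition to \eqref{Estanding}, we assume that
\begin{equation}\label{Emu}
\mu:=\min\{j,k\}\geq\max\{249\,\delta,\ 1000\}.
\end{equation}
Recall that $\delta\geq0$. We put
\[
\varepsilon:=2\delta+4,\qquad\eta:=5\delta+8 .
\]
By \eqref{Emu}, both $j$ and $k$ are at least $124\,\delta+500$. We use this freely
when comparing them with $\delta$, $\varepsilon$ and $\eta$.

\subsection{Affine coordinates}

Fix distinct $a,b\in Z$, and put $Z_0:=Z\setminus\{a,b\}$. Thus
\[
|Z_0|=M+k-2=2j+k+\delta .
\]
Choose a basis $\xi_0,\xi_1,\xi_2$ of $B$ with $P_a=\langle\xi_0,\xi_1\rangle$ and
$P_b=\langle\xi_0,\xi_2\rangle$. By the arc property, $\xi_0$ has no zero on $Z_0$,
and the functions
\[
u:=\xi_1/\xi_0,\qquad v:=\xi_2/\xi_0
\]
are injective on $Z_0$. They are affine coordinates on the plane containing the
points $\ell_c$, and $u$ is the projection from $\ell_a$. Extending scalars, we put
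\[
E:=(\varphi_a\xi_0^{\,j})^{-1}\cdot(D\otimes\Fb)|_{Z_0}\ \subseteq\ \Fb^{Z_0}.
\]
This is an MDS code of dimension $M$ and codimension $k-2$.

\begin{lemma}\label{LE}
The code $E$ has the following properties.
\begin{itemize}
\item[(i)] $1,u,\dots,u^j\in E$.
\item[(ii)] $\dim(E+vE)\leq M+\varepsilon$ and
$\dim(E+vE+v^2E)\leq M+2\varepsilon$.
\item[(iii)] For $1\leq l\leq j+1$, the space
$E_l:=\{f\mid f,vf,\dots,v^lf\in E\}$ has codimension at most $2\delta+4l+2$ in $E$.
\end{itemize}
\end{lemma}

\begin{proof}
Assertion (i) is Corollary \ref{Cblock}. Assertion (ii) follows from Theorem
\ref{Tgrowth}, (i), and \eqref{Econcave}. For (iii), let $T$ be the space of vectors
that vanish at $a$ and $b$ and are orthogonal to $KP_b^{\,l}$. Then
$TP_b^{\,l}\subseteq D$, so $(\varphi_a\xi_0^{\,j})^{-1}\xi_0^{\,l}\,T\subseteq E_l$.
By Theorem \ref{Tgrowth}, (ii), we have
$\dim T\geq N-2-(k+2\delta+4l)=M-(2\delta+4l+2)$.
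\end{proof}

\subsection{A relation of degree at most two}

For $G\in\Fb[U,V]$, we call $c\in Z_0$ a \emph{zero} of $G$ if $G(u(c),v(c))=0$.

\begin{prop}\label{Prel}
There is an irreducible polynomial $H\in\Fb[U,V]$ with the following properties.
Here $\theta:=\deg_VH$, $e:=\deg_UH$, and $h\in\Fb[U]$ is the coefficient of
$V^\theta$.
\begin{itemize}
\item[(i)] $\theta\in\{1,2\}$ and $1\leq e\leq j-\varepsilon$. If $\theta=2$, then
$e\leq\eta$.
\item[(ii)] The set $Z^*$ of zeros of $H$ at which $h(u)\neq0$ has at least
$|Z_0|-\eta$ elements.
\end{itemize}
\end{prop}

\begin{proof}
Consider the polynomials with $\deg_V\leq2$ that vanish on all of $Z_0$. Since $u$
is injective, they form an $\Fb[U]$-submodule of $\Fb[U]^3$ of colength $|Z_0|$. Take
a reduced basis $G_1,G_2,G_3$ of this module (cf.~\cite[\S\,6.3]{Kai}), with
$U$-degrees $e_1\leq e_2\leq e_3$. Then $e_1+e_2+e_3=|Z_0|$, and the elements of
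$U$-degree at most $j$ form a space of dimension $\sum_r\max\{0,j+1-e_r\}$. By Lemma
\ref{LE}, (i) and (ii), the $3(j+1)$ functions $u^\alpha v^\beta$ with
$\alpha\leq j$ and $\beta\leq2$ span a space of dimension at most $M+2\varepsilon$.
Hence
\begin{equation}\label{Ecount}
\sum_{r=1}^3\max\{0,j+1-e_r\}\ \geq\ 3(j+1)-M-2\varepsilon=j+1-\eta .
\end{equation}
If $e_3\leq j$, then the left-hand side equals $j+3-k-\delta$, which is too small.
So $e_3>j$. We distinguish two cases.

\emph{Case 1: $e_2\leq j$.} Here \eqref{Ecount} gives $e_1+e_2\leq j+1+\eta$.
Homogenize $G_1$ and $G_2$ in $V$ to binary quadratic forms. Their resultant is a
polynomial in $U$ of degree at most $2(e_1+e_2)<|Z_0|$. It vanishes at every $u(c)$,
so it is zero. By Gauss's lemma, we can write $G_r=H\widetilde G_r$ ($r=1,2$), where
$H$ is primitive over $\Fb[U]$ and all three factors have $V$-degree at most $1$.

The determinant of the coefficients of $\widetilde G_1$ and $\widetilde G_2$ is a
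nonzero polynomial in $U$, because $G_1$ and $G_2$ are independent. Its degree is at
most $e_1+e_2-2e$, where $e=\deg_UH$. It vanishes at $u(c)$ whenever $c$ is not a
zero of $H$. So the number $s$ of such $c$ satisfies
\[
2e+s\leq j+1+\eta .
\]
In particular, $H$ has a zero. Being primitive and nonconstant, it is irreducible of
$V$-degree $1$. The displayed bound implies the hypotheses of Lemma \ref{Llinear}
below, so $s\leq\varepsilon$.

\emph{Case 2: $e_2>j$.} Here \eqref{Ecount} gives $e_1\leq\eta$. Suppose first that
$G_1=g(U)H$ with $H$ irreducible of $V$-degree $2$. Then at most
$\deg g+\deg h\leq\eta$ points lie outside $Z^*$, as required.

Otherwise, $G_1$ is the product of a polynomial in $U$ of degree at most $\eta$ and
of one or two irreducible factors of $V$-degree $1$. One of these factors, say $H$,
has at least $(|Z_0|-\eta)/2$ zeros. We then have $e\leq\eta$, and the number $s$ of
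remaining points is at most $j+(k+\delta+\eta)/2$. So Lemma \ref{Llinear} applies
again, and $s\leq\varepsilon$.

It remains to make two observations. If $\theta=1$, then the two coefficients of $H$
are coprime, so $h(u)\neq0$ at every zero of $H$. In all cases $e\geq1$, because $v$
is injective and $H$ has more than two zeros.
\end{proof}

Here is the lemma invoked in both cases.

\begin{lemma}\label{Llinear}
Let $H$ be a polynomial with $\deg_VH=1$ and $\deg_UH=e$, and let $s$ be the number
of points of $Z_0$ that are not zeros of $H$. If $e\leq j-\varepsilon$ and
$e+s\leq j+k-\varepsilon-2$, then $s\leq\varepsilon$.
\end{lemma}

\begin{proof}
The functions $H(u,v)g(u)$ with $\deg g\leq j-e$ form a subspace of $E+vE$. It has
dimension $r:=\min\{s,j-e+1\}$ and is supported on $s$ points. By Lemma \ref{LE},
(ii), its intersection with $E$ has dimension at least $r-\varepsilon$. Suppose that
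$s>\varepsilon$. Then $r-\varepsilon>0$, and since $E$ is MDS of codimension $k-2$,
we obtain $r-\varepsilon\leq s-(k-2)$. For $r=s$, this contradicts
$k>\varepsilon+2$. For $r=j-e+1$, it contradicts the bound on $e+s$.
\end{proof}

\subsection{The degree of the relation}

The degree $e$ could still be proportional to $q$. We now bound it by using Lemma
\ref{LE}, (iii). On the curve $H=0$, each multiplication by $v$ enlarges a big space
of functions by about $e$ dimensions, whereas $E_l$ shrinks by only about $4$
dimensions at each step.

\begin{prop}\label{Pdeg}
The polynomial $H$ of Proposition \ref{Prel} satisfies $e<100N/\mu$.
\end{prop}

\begin{proof}
Suppose that $e\geq100N/\mu$. Let $R:=\Fb[U,V]/(H)$, and let $\ev:R\to\Fb^{Z^*}$ be
the evaluation map. The monomials $U^\alpha V^\beta$ with $\alpha<e$ are linearly
independent in $R$. For $i\geq0$, let $W_i$ be the span of those with $\beta\leq i$,
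so that $\dim W_i=e(i+1)$. Using the equation $H=0$ to lower the $V$-degree, we find
by induction that
\begin{equation}\label{Ereduce}
h^iW_i\subseteq\langle U^\alpha V^\beta\mid\alpha<e(i+1),\ \beta<\theta\rangle .
\end{equation}
Put $t:=\lfloor(j+1)/e\rfloor-1\geq0$, and let $l$ be the least integer with
$e(t+l+1)\geq M+k/2$. Then $l\geq1$ and $e(t+l)<M+k/2<N$. In particular,
$l\leq\mu/100$, so Lemma \ref{LE}, (iii), applies to $l$.

\emph{Step 1: $\dim\ev(W_{t+l})\geq M+k/2$.} Recall that $|Z^*|\geq M+k-2-\eta$. If
$\theta=1$, then \eqref{Ereduce} is an equality, by comparing dimensions. Since $u$
is injective, it follows that $\dim\ev(W_{t+l})=\min\{e(t+l+1),|Z^*|\}$, which is at
least $M+k/2$. If $\theta=2$, then B\'ezout's theorem on $\PP^1\times\PP^1$ shows
that a nonzero element of $W_{t+l}$ has at most
\[
e(t+l)+2(e-1)<M+k/2+2\eta\leq|Z^*|
\]
zeros on the curve $H=0$. So $\ev$ is injective on $W_{t+l}$, and the claim follows.

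\emph{Step 2: a large subspace of $W_{t+l}$ has image of dimension at most $M$.} By
\eqref{Ereduce} and Lemma \ref{LE}, (i), we have
$\ev(h^tW_t)\subseteq(E+vE)|_{Z^*}$. Put
\[
W:=\{f\in W_t\mid\ev(h^tf)\in E_l|_{Z^*}\},\qquad
W^+:=W+VW+\dots+V^lW\subseteq W_{t+l}.
\]
By Lemma \ref{LE}, (ii) and (iii), the codimension of $W$ in $W_t$ is at most
\[
\gamma:=4\delta+4l+6 .
\]
By the definition of $E_l$, we have $\ev(h^tW^+)\subseteq E|_{Z^*}$. As $h(u)$ has
no zero on $Z^*$, this implies that $\dim\ev(W^+)\leq M$.

To estimate $\dim W^+$, regard $W$ as a space of vectors in $\Fb[V]^e$ of degree at
most $t$, and let $r$ be its rank over $\Fb(V)$. The projection to some $r$
coordinates is injective on $W$, so $\dim W\leq r(t+1)$. The increments of
$i\mapsto\dim(W+\dots+V^iW)$ are nonincreasing by \eqref{Econcave}, and this
dimension is at least $r(i+1)$ for all $i$. So every increment is at least $r$, and
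\[
\dim W^+\geq\dim W+lr\geq\frac{t+l+1}{t+1}\dim W .
\]
Hence the codimension of $W^+$ in $W_{t+l}$ is at most $\gamma(t+l+1)/(t+1)$.

\emph{Step 3: the contradiction.} The two steps together give
\[
\frac k2\leq\gamma\cdot\frac{e(t+l+1)}{e(t+1)} .
\]
Here $e(t+1)\geq j/2$. Also, $e(t+l+1)\leq M+k/2+e\leq3j+k/2$, because
$e\leq j-\varepsilon$. The fraction is therefore at most $6+k/j\leq7k/\mu$, and so
$\gamma\geq\mu/14$. On the other hand, \eqref{Emu} and $l\leq\mu/100$ give
\[
\gamma\leq\frac{4\mu}{249}+\frac{\mu}{25}+6<\frac\mu{14}.
\]
This is a contradiction.
\end{proof}

Taking the projective closure of $H=0$, we may summarize this section as follows.

\begin{cor}\label{Ccurve}
For every $a\in Z$, there is an irreducible plane curve $Y_a$ over $\Fb$, of degree
less than $100N/\mu+2$, which contains all but at most $5\delta+10$ of the points
$\ell_c$ $(c\in Z)$, and on which the projection from $\ell_a$ has degree $1$ or $2$.
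\end{cor}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of the main theorem}\label{S5}

In this section, we consider an arc satisfying the hypotheses of Theorem \ref{TA}. By
Remark \ref{RMDS}, it has at most $q+1$ points, so $0\leq\delta\leq\mu_0/250$. Since
$\mu_0\leq q/4$, we have $\sqrt q\geq1000$. Moreover, $\mu\geq\mu_0-\delta$, and
hence
\begin{equation}\label{Efinal}
\mu\geq249\,\delta,\qquad\mu\geq249\sqrt q .
\end{equation}
Thus \eqref{Estanding} and \eqref{Emu} hold. We first show that the projection from
an arbitrary set $A$ of $k-3$ indices lies on a conic.

\subsection{A conic through most of the points}

\begin{prop}\label{Pconic}
There is a smooth conic $Y$ over $\F$ containing all but at most $5\delta+10$ of the
points $\ell_c$ $(c\in Z)$.
\end{prop}

\begin{proof}
Since $N\leq q$, the curves $Y_a$ of Corollary \ref{Ccurve} have degree less than
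$\frac{100}{249}\sqrt q+2<\frac12\sqrt q$. Any two of them have at least
$N-10\delta-20>q/2$ rational points in common. By B\'ezout's theorem, they all
coincide with one curve $Y$. For the same reason, $Y$ coincides with its Frobenius
conjugate, so it is defined over $\F$.

The curve $Y$ has fewer than $(\deg Y)^2<N$ singular points. So some $\ell_a$ is not
a singular point of $Y$, and the projection from it has degree at least $\deg Y-1$.
It follows that $\deg Y\leq3$. Since $Y$ is not a line, it remains to exclude a
cubic.

Suppose that $Y$ is a cubic. Its smooth rational points form an abelian group
$\Gamma$ of order at most $q+1+2\sqrt q$. Three distinct points of $\Gamma$ are
collinear exactly when their sum is a certain fixed element $o$. Let
$\Sigma\subseteq\Gamma$ consist of the points of the arc. By \eqref{Efinal},
\[
|\Sigma|\geq N-5\delta-11=\frac q2+j-5\delta-8>\frac q2+\sqrt q+2 .
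\]
The sets $\{p\in\Gamma\mid2p=o-p_0\}$, for $p_0\in\Sigma$, are pairwise disjoint. As
$|\Gamma|<2|\Sigma|$, we can choose $p_0$ for which this set has at most one element.
For all $p\in\Sigma$, with at most three exceptions, the points $p_0$, $p$ and
$o-p_0-p$ are then distinct, so that $o-p_0-p\notin\Sigma$. Hence
$|\Sigma|-3\leq|\Gamma|-|\Sigma|$. This contradicts the lower bound for $|\Sigma|$.
\end{proof}

\subsection{The remaining points}

\begin{prop}\label{Pall}
The conic $Y$ contains $\ell_c$ for every $c\in Z$.
\end{prop}

\begin{proof}
The results above hold for any coordinates on $X$ and any scaling of the $L_c$. So we
may assume that $Y=\{(1:\tau:\tau^2)\}\cup\{(0:0:1)\}$, and that
$\ell_c=(1,\tau_c,\tau_c^2)$ for all $c$ in a set $Z_1\subseteq Z$ with
$|Z_1|\geq N-5\delta-11$.

Suppose that some $\ell_z=(z_0,z_1,z_2)$ is not on $Y$, i.e., $z_0z_2\neq z_1^2$. Put
$G:=Z_1\cup\{z\}$, and write $|G|=m+3+j_1$. Then
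\[
j-5\delta-10\leq j_1\leq j .
\]
We shall show that the words supplied by Corollary \ref{Cblock} span a space of
dimension greater than $M$.

Let $a\in Z_1$. For each $e\in Z\setminus G$, the vector
$(\det(\ell_a,\ell_c,\ell_e))_c$ lies in $P_a$. Multiplying $\varphi_a$ by these
$j-j_1$ vectors, we see that for each $\xi\in P_a^{\,j_1}$ there is a word of $D$
whose coordinate at $c\in Z_1\setminus\{a\}$ is
\begin{equation}\label{Eword}
\xi_c\prod_{e\in G\setminus\{a,c\}}\det(\ell_a,\ell_c,\ell_e)^{-1}.
\end{equation}
We may take $\xi_c=(\tau_a+\tau_c)^{j_1}g(\tau_c)$ for any polynomial $g$ of degree
at most $j_1$. Put
\[
\beta_a(\tau):=(z_0\tau_a+z_1)\tau+(z_1\tau_a+z_2),\qquad
\pi_c:=\prod_{e\in Z_1\setminus\{c\}}(\tau_c+\tau_e).
\]
Then $\det(\ell_a,\ell_c,\ell_z)=(\tau_a+\tau_c)\beta_a(\tau_c)$. In particular,
$\beta_a(\tau_c)\neq0$. The other determinants in \eqref{Eword} are Vandermonde
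determinants. Therefore \eqref{Eword} equals
\[
\frac{(\tau_a+\tau_c)^{1-m}\,g(\tau_c)}{\pi_a\pi_c\,\beta_a(\tau_c)}
=\frac{f_{a,g}(\sqrt{\tau_c})}{\pi_a\pi_c},
\qquad\text{where}\quad
f_{a,g}(T):=\frac{(T+\sqrt{\tau_a})\,g(T^2)}{\beta_a(T^2)} .
\]
Here we used that $y^{1-m}=\sqrt y$ for $y\in\F^\times$.

Since $z_0z_2\neq z_1^2$, the polynomial $\beta_a$ has degree $1$ for all but at most
one $a\in Z_1$, and its root determines $a$. Choose a set $A_1\subseteq Z_1$ of
$r:=11\delta+23$ indices with $\deg\beta_a=1$. Let $\mathcal F$ be the span of the
rational functions $f_{a,g}$ with $a\in A_1$. Taking $g$ divisible by $\beta_a$, for
two values of $a$, we see that $\mathcal F$ contains all polynomials of degree at
most $2j_1-1$. Each of the $r$ functions $f_{a,1}$ has a single finite pole, and
these poles are distinct. Hence
\[
\dim\mathcal F\geq2j_1+r\geq2j+\delta+3>M .
\]
Over the common denominator $\prod_{a\in A_1}\beta_a(T^2)$, an element of
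$\mathcal F$ has a numerator of degree at most $2j_1-1+2r$. This is smaller than
$|Z_1\setminus A_1|=m+2+j_1-r$, because $m+3-j_1\geq k+\delta+2>3r$. So evaluation at
the points $\sqrt{\tau_c}$ ($c\in Z_1\setminus A_1$) is injective on $\mathcal F$.
After division by the $\pi_c$, its image lies in $D|_{Z_1\setminus A_1}$. This
contradicts $\dim D=M$.
\end{proof}

\subsection{Normal rational curves and Reed--Solomon codes}

\begin{thm}\label{Tmain}
An arc satisfying the hypotheses of Theorem \ref{TA} is contained in a normal
rational curve.
\end{thm}

\begin{proof}
Use $L_1,\dots,L_k$ as a basis, and write $L_c=\sum_{i=1}^ka_{ic}L_i$ for $c>k$. All
the minors of the matrix $(a_{ic})$ are nonzero. Choose three indices
$i_1,i_2,i_3\leq k$, and project from the other $k-3$ basis elements. The projection
consists of the three coordinate points and the points
$(a_{i_1c}:a_{i_2c}:a_{i_3c})$. By Proposition \ref{Pall}, it lies on a conic. A
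conic through the coordinate points has an equation of the form
$\lambda_1y_2y_3+\lambda_2y_1y_3+\lambda_3y_1y_2=0$. So the rows $i_1,i_2,i_3$ of the
matrix $(a_{ic}^{-1})$ are linearly dependent.

Hence $(a_{ic}^{-1})$ has rank at most $2$. That is, there are
$p_1,\dots,p_n\in\F^2$ with $a_{ic}^{-1}=\det(p_i,p_c)$ for $i\leq k<c$. No two of
these vectors are proportional, since the minors of $(a_{ic})$ of orders $1$ and $2$
are nonzero. The forms
\[
f_i(p):=\prod_{l\leq k,\ l\neq i}\det(p_l,p)\qquad(1\leq i\leq k)
\]
are a basis of the binary forms of degree $k-1$. For every $c\leq n$, the sum
$\sum_if_i(p_c)L_i$ is a nonzero multiple of $L_c$. Thus the normal rational curve
$p\mapsto\sum_if_i(p)L_i$ contains the arc.
\end{proof}

\begin{cor}\label{Ccodes}
Under the hypotheses of Corollary \ref{CB}, every linear $[n,k]$ MDS code over $\F_q$
is a generalized Reed--Solomon code.
\end{cor}

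\begin{proof}
Both classes of codes are closed under duality. So we may assume that
$\alpha q\leq k\leq(\frac12-\alpha)q$. Then $\mu_0\geq\alpha q\geq250\sqrt q$ and
$n\geq q+1-\mu_0/250$, and Theorem \ref{Tmain} applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
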